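\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\tmem}{T_{\mathrm{mem}}}
\DeclareMathOperator{\im}{im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Doubly exponential memory time of Haah's cubic code\\ at thermal equilibrium}
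\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Haah's cubic code is a three-dimensional quantum analogue of the triangular plaquette model. Bravyi and Haah proved that its memory time at inverse temperature $\beta$ grows with the side $L$ of the torus until thermal defects appear, at $L=e^{\Theta(\beta)}$, where it reaches $e^{\Theta(\beta^2)}$. This is commonly regarded as the best the code can do.

We show that, at thermal equilibrium, the growth continues up to doubly exponential sizes, in spite of a positive density of defects, and that
\[\exp\left(e^{\beta/C}\right)\le\sup_L\tmem(\beta,L)\le\exp\left(e^{C\beta}\right).\]
The lower bound holds for every translation-invariant topological stabiliser code on qubits without string operators, and for classical codes such as the triangular plaquette model. If the initial syndrome is recorded, the encoded state can be recovered after a doubly exponential time even as $L\to\infty$.

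The main ingredients are a bound on the number of minimal neutral sets of defects, obtained from unit equations in characteristic two, and a confinement theorem which replaces the logarithmic energy barrier when the energy is extensive.
\end{abstract}

\tableofcontents

\section{Introduction}
A ferromagnet remembers the sign of its magnetisation without outside help. A \emph{self-correcting quantum memory} should do the same for a qubit. The four-dimensional toric code has this property \cite{AHHH}. In two and three dimensions the toric code fails, because it has point defects which travel at no energy cost, dragging a string of errors behind them (see \cite{Brown} for a review).

Glassy spin systems suggest a remedy. In the triangular plaquette model \cite{NM}, an isolated defect can only move by branching, which leads to a logarithmic energy barrier and to the super-Arrhenius time scale $e^{\Theta(\beta^2)}$ \cite{GN,BHM}. Haah's \emph{cubic code} \cite{H11} is a translation-invariant quantum code in three dimensions built on the same principle. Bravyi and Haah \cite{BH11,BH13} proved that its memory time on a torus of side $L$ is at least $L^{c\beta}$, provided that $L\le e^{c\beta}$. Beyond such sizes, a typical configuration has more defects than the height of the barrier, so the barrier gives no information. Simulations of their decoder show a maximal lifetime $e^{\Theta(\beta^2)}$. This law has become the standard description of the cubic code and its relatives \cite{Brown,SY}, and it is also the one fitted in the recent study \cite{XX}.

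Informally, we prove that this saturation is not intrinsic to the code. Thermal defects, although numerous, are frozen, and a suitable decoder can tell their fluctuations apart even when these overlap in space. As a result, the equilibrium memory time keeps growing until $L$ is doubly exponential in $\beta$, and its largest value is $\exp(e^{\Theta(\beta)})$.

\subsection{Model and notation}
We use the language of lamps and switches of \cite{BHM}, together with the polynomial formalism of \cite{H13}. Let $R=\F_2[x_1^{\pm1},\dots,x_d^{\pm1}]$. Place $s$ \emph{switches} and $r$ \emph{lamps} at each site of $\Z^d$. We identify finite sets of switches and of lamps with elements of $R^s$ and $R^r$, so that addition is symmetric difference and multiplication by $x^u$ is translation by $u\in\Z^d$.

A \emph{lamp system} is an $R$-linear map $\partial\colon R^s\to R^r$. The switch $v$ toggles the lamps in $\partial v$. A set $E$ of switches is an \emph{error}, and $\partial E$ is its \emph{syndrome}. Distances are $\ell^\infty$ distances between sites, and $B(y,a)$ is the ball of radius $a$ around $y$. Fix an integer $\Delta\ge1$ bounding $|\partial v|$ and the diameter of $\{v\}\cup\partial v$ for all $v$. The letter $C$ denotes large constants which depend only on $\partial$ and may change from line to line.

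The \emph{charge} of a finite set of lamps is its class in $M=R^r/\im\partial$. Sets of charge zero are \emph{admissible}.

\begin{definition}[Stringless and irredundant systems]
A lamp system is \emph{stringless} if $x^ua\ne a$ for all $a\in M\setminus\{0\}$ and $u\in\Z^d\setminus\{0\}$. It is \emph{irredundant} if $gM=0$ for some $g\in R\setminus\{0\}$.
\end{definition}

The first condition says that no charge can be transported without creating others. It follows from the no-strings rule of \cite{BH11}. The second says that the lamps satisfy no finite parity constraint.

\paragraph{Dynamics.}
Consider the system on the torus $(\Z/L\Z)^d$. A set of diameter at most $L/4$ lifts to $\Z^d$, and we apply notions defined in $\Z^d$ to it through this lift. The group $\cS$ of \emph{trivial errors} is the projection to the torus of $\ker\partial\subseteq R^s$. Set $z=e^{-2\beta}$. The Boltzmann measure on errors is $\mu(E)\propto z^{|\partial E|}$, and $\pi$ is the law of $\partial E$ under $\mu$.

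In the \emph{Glauber dynamics}, $E$ jumps to $E+v$ at rate $c_v(E)=h(|\partial(E+v)|-|\partial E|)$. Here $h$ is any function such that $1/2\le h(-j)\le1$ and $h(j)=z^jh(-j)$ for $j\ge0$, which covers the heat bath and Metropolis rates. We write $(E_t)_{t\ge0}$ for the stationary process and $\omega_t=\partial E_t$. The Dirichlet form is
\[\cD(f)=\frac12\sum_v\mu\left(c_v(E)\,(f(E+v)-f(E))^2\right).\]

A \emph{logical observable} is a character $\chi$ of the group of errors which is trivial on $\cS$, but not on all errors with empty syndrome. Following \cite{AHHH}, a \emph{dressing} of $\chi$ is a nonzero function $f(E)=\chi(E)g(\partial E)$, with $g$ real. We define the \emph{memory time} by
\begin{equation}\label{eq:tmem}
T_\chi=\sup\left\{\frac{\mu(f^2)}{\cD(f)}: f\text{ is a dressing of }\chi\right\},\qquad \tmem(\beta,L)=\min_\chi T_\chi.
\end{equation}
Thus $1/T_\chi$ is the slowest rate at which the autocorrelation of a dressing of $\chi$ decays.

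\paragraph{Stabiliser codes.}
A translation-invariant stabiliser code has finitely many qubits and $r$ Pauli generators per site. The generators commute, and the Hamiltonian is minus their sum. We assume that their common $+1$ eigenspace on the torus, the \emph{code space}, is nonzero. The switches are the single-qubit operators $X$ and $Z$, and the lamps are the generators. An error $E$ is a Pauli operator $P_E$ up to a phase, and $\partial E$ lists the generators anticommuting with it. The code is \emph{topological} if every finitely supported Pauli operator on $\Z^d$ commuting with all generators is a product of generators, up to a phase. In this case $\cS$ is the stabiliser group.

The Davies generator $\mathcal L$ has jump operators $\sqrt{h(j)}P_v\Pi_{v,j}$, where $\Pi_{v,j}$ projects on the syndromes $\omega$ with $|\omega+\partial v|-|\omega|=j$. For any state $\rho$ on the code space, it is immediate that
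\[e^{t\mathcal L}\left(P_E\rho P_E^\dagger\right)=\bbE\left[P_{E_t}\rho P_{E_t}^\dagger\,\middle|\,E_0=E\right].\]
A \emph{decoder} is a map $F$ from syndromes to errors with $\partial F(\omega)=\omega$. It defines the \emph{thermal encoding}, also used in \cite{BDL},
\[\rho\mapsto\sum_\omega\pi(\omega)P_{F(\omega)}\rho P_{F(\omega)}^\dagger,\]
which sends the maximally mixed code state to the Gibbs state. To read the memory, one measures the syndrome $\omega$ and applies $P_{F(\omega)}$. For a topological code, encoding, waiting a time $t$ and reading is a channel within diamond distance $2\varepsilon_F(t)$ of the identity, where
\[\varepsilon_F(t)=\bbP\left(E_0+E_t+F(\omega_0)+F(\omega_t)\notin\cS\right).\]

\subsection{Results}
Our main result determines the order of the optimal lifetime of the cubic code, whose definition is recalled in Section~\ref{sec:applications}.

\begin{theorem}[Memory time of the cubic code]\label{th:main}
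There exists $C$ such that, for all $\beta\ge C$, the cubic code satisfies
\[\exp\left(e^{\beta/C}\right)\le\sup_{L\ge2}\tmem(\beta,L)\le\exp\left(e^{C\beta}\right).\]
\end{theorem}

The lower bound only uses the absence of strings, and it protects all encoded qubits at once.

\begin{theorem}[Growth up to doubly exponential sizes]\label{th:lower}
For any stringless lamp system there exists $C$ such that the following holds. If $\beta\ge C$ and $C\le L\le\exp(e^{\beta/C})$, then there is a decoder $F$ such that, for all $t\ge0$,
\[\varepsilon_F(t)\le t\,L^{-\beta/(C\ln\ln L)}.\]
Moreover, $T_\chi\ge L^{\beta/(C\ln\ln L)}$ for every logical observable $\chi$.
\end{theorem}

The restriction on $L$ disappears if the syndrome is measured both at the beginning and at the end of the storage. No action is taken in between.

\begin{theorem}[Thermodynamic limit]\label{th:large}
For any stringless lamp system there exists $C$ such that, for every $\beta\ge C$, there is $c>0$ with the following property. For all large $L$, there is a map $G$ from syndromes to errors such that, for all $t\le\exp(e^{\beta/C})$,
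\[\bbP\left(E_0+E_t+G(\omega_0+\omega_t)\notin\cS\right)\le e^{-cL}.\]
\end{theorem}

Finally, the double exponential cannot be improved without redundant generators.

\begin{theorem}[Upper bound]\label{th:upper}
For any irredundant topological stabiliser code there exists $C$ such that $T_\chi\le\exp(e^{C\beta})$ for all $\beta\ge C$, all $L$ and all logical observables $\chi$.
\end{theorem}

Let us point out the limits of these results. They concern a memory whose syndrome is initially at equilibrium, whereas \cite{BH13} starts from a ground state. We do not know whether the doubly exponential lifetime holds for that initial condition. For $L\le e^{c\beta}$, our exponent is smaller than that of \cite{BH13} by the factor $\ln\ln L$. Lastly, we do not show that $F$ is efficiently computable, although we do obtain a polynomial time decoder in Theorem~\ref{th:lower} when the initial syndrome is recorded (see the end of Section~\ref{subsec:lower}).

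\subsection{Further motivation and context}
\subsubsection{From plaquette models to quantum memories}
Our starting point is the work of Bartholdi, Hartarsky and Mitrofanov \cite{BHM} on the triangular plaquette model. Besides the logarithmic barrier, they found \emph{entangled} configurations, whose barrier is polynomial. These are designed so that their lamps are far apart in an arithmetic metric generated by the smallest admissible sets. We take from their construction the idea that the relevant distance between defects is arithmetic rather than Euclidean. A typical thermal syndrome turns out to be sparse in such a sense.

The resulting picture, in which the Gibbs state splits into many long-lived components each carrying a copy of the code, resembles the topological quantum spin glass of \cite{PRBK} on expander graphs. Here it holds in Euclidean space, up to a finite but doubly exponential scale.

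\subsubsection{Partial self-correction}
Doubly exponential lifetimes in three dimensions are known for layer codes \cite{W} (see also \cite{Gu}), and a fully self-correcting memory was recently constructed by Balasubramanian, Davydova and Lin \cite{BDL}. These codes are not translation-invariant, and their energy barriers are polynomial in $L$. Theorem~\ref{th:main} shows that a translation-invariant code with a logarithmic barrier already reaches the doubly exponential scale.

In the other direction, Stengele, Caha, Capel and Warzel \cite{SCCW} proved that the cubic code thermalises rapidly at any fixed temperature. Yin, Li, Placke and Khemani \cite{YLPK} proved fast mixing for all local stabiliser Hamiltonians without local redundancies. Theorem~\ref{th:upper} is in the same spirit. We give a short independent proof of it because we need the dependence on $\beta$. Our main contributions are Theorems~\ref{th:lower} and~\ref{th:large}.

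\subsubsection{Unit equations}
Admissible sets correspond to vanishing sums of elements of a finitely generated multiplicative group in characteristic two. The structure of such sums was described by Derksen and Masser \cite{DM} and by Adamczewski and Bell \cite{AB}, and for the Ledrappier subshift in \cite{ABB}. Frobenius descent, and the existence of a finite set stable under Cartier operators, are taken from this literature. We need a quantitative statement, in which the count is polynomial per term when both the number of terms and the logarithm of the exponents grow.

\subsection{Outline of the paper}
Section~\ref{sec:comb} contains two deterministic results. The first (Theorem~\ref{th:count}) shows that there are few minimal admissible sets. The second (Theorem~\ref{th:confine}) shows that, as long as no small cluster of such sets contains many ON lamps, the change of the syndrome splits into admissible pieces of bounded diameter. The total number of ON lamps plays no role in it. This yields a local decoder.

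In Section~\ref{sec:proba}, a union bound shows that the hypothesis of Theorem~\ref{th:confine} holds for a doubly exponential time, and we prove Theorems~\ref{th:lower} and~\ref{th:large}. The proof of Theorem~\ref{th:upper} is given there too and does not use these two results. In Section~\ref{sec:applications}, we deduce Theorem~\ref{th:main} and treat further codes.

\section{Combinatorial results}\label{sec:comb}
Throughout this section, except in Lemmas~\ref{lem:fill} and~\ref{lem:islands}, the lamp system is stringless.

\subsection{Enumerative combinatorics: counting circuits}
\begin{definition}[Circuit and cluster]
A \emph{circuit} is a minimal nonempty admissible set. A \emph{cluster} is a finite family of circuits whose intersection graph is connected. Its \emph{cost} is the sum of their sizes, and its lamps are those of their union.
\end{definition}

Every admissible set is a disjoint union of circuits.

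\begin{theorem}[Circuits are few]\label{th:count}
For integers $Q\ge2$ and $1\le n\le Q$, each lamp belongs to at most $Q^{Cn}$ circuits of size $n$ and diameter at most $2^Q$. It also belongs to at most $Q^{Cn}$ clusters of cost at most $n$ and diameter at most $2^Q$.
\end{theorem}

We deduce this from a statement on fields. Let $K$ be a finitely generated field of characteristic two, and let $\Gamma\subset K^*$ be a subgroup isomorphic to $\Z^d$. Fix a basis of $\Gamma$, and let $\|u\|$ be the $\ell^\infty$ norm of the exponents of $u\in\Gamma$. Given $Q\ge2$ and $c_1,\dots,c_n\in K$, a \emph{solution} of
\begin{equation}\label{eq:unit}
c_1u_1+\dots+c_nu_n=0
\end{equation}
will mean a tuple in $\Gamma^n$ satisfying \eqref{eq:unit}, with no vanishing nonempty proper subsum and with $\|u_i/u_j\|\le2^Q$ for all $i,j$. Solutions are counted up to a common factor, so we may take $u_1=1$.

\begin{prop}[Unit equations]\label{prop:unit}
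For any finite $A_0\subset K$ there is $C=C(K,\Gamma,A_0)$ such that, if $n\le Q$ and all $c_i\in A_0$, then \eqref{eq:unit} has at most $Q^{Cn}$ solutions.
\end{prop}

In its proof, constants depend on $K$, $\Gamma$ and $A_0$.

\subsubsection{Renormalisation}
Write $K^{(4)}$ and $\Gamma^{(4)}$ for the sets of fourth powers. We may assume that
\begin{equation}\label{eq:saturated}
\Gamma\cap K^{(4)}=\Gamma^{(4)}.
\end{equation}
Indeed, $K^*$ modulo torsion is free abelian, since it embeds in the divisor group of a normal projective model of $K$. The group $\{f\in K^*:f^{2^j}\in\Gamma\text{ for some }j\}$ is torsion-free of rank $d$, so it is isomorphic to $\Z^d$. It satisfies \eqref{eq:saturated}, and we may replace $\Gamma$ by it at the price of multiplying $Q$ by a constant.

Let $\Gamma_0\subset\Gamma$ consist of the elements with exponents in $\{0,1,2,3\}$. Fix a basis $(\varepsilon_l)$ of $K$ over $K^{(4)}$; it is finite. Define additive maps $\phi_l$ and $\psi_{a,l,l'}$, for $a\in K$, by
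\[f=\sum_l\phi_l(f)^4\varepsilon_l,\qquad \psi_{a,l,l'}(f)=\phi_l(a)\phi_{l'}(f)+\phi_{l'}(a)\phi_l(f).\]
They play the role of the renormalisation map of \cite{BHM}. Each of these maps $\phi$ satisfies $\phi(v^4f)=v\phi(f)$. Moreover, for $a\ne0$,
\begin{equation}\label{eq:kernel}
\psi_{a,l,l'}(f)=0\text{ for all }l,l'\quad\Longleftrightarrow\quad f\in aK^{(4)}.
\end{equation}

\begin{lemma}[A finite stable set]\label{lem:stable}
There is a finite set $A$ with $A_0\cup\{0,1\}\subseteq A\subset K$ such that $\phi_l(a)\in A$ and $\psi_{a,l,l'}(a')\in A$ for all $a,a'\in A\Gamma_0$ and all $l,l'$.
\end{lemma}
\begin{proof}
Choose generators $b_1,\dots,b_k$ of the field $K$ which include the elements of $A_0\cup\Gamma_0$. Let $\delta\in\F_2[b_1,\dots,b_k]$ be a common denominator of the elements $\phi_l(b^\alpha)$ with $\alpha\in\{0,1,2,3\}^k$. Set $b_0=1/\delta$ and $\cO=\F_2[b_0,\dots,b_k]$. Each element of $\cO$ has the form $b_0^{4j}f$ with $f\in\F_2[b_1,\dots,b_k]$, so $\phi_l(\cO)\subseteq\cO$.

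Let $\deg f$ be the least degree of a polynomial in $b_0,\dots,b_k$ representing $f\in\cO$. Taking fourth powers out of each monomial gives $\deg\phi_l(f)\le(\deg f)/4+C$. Let $A=\{f\in\cO:\deg f\le H\}$. The elements in the statement have degree at most $(H+1)/2+2C$, which is at most $H$ for $H$ large.
\end{proof}

Call the elements of $A\Gamma=A\Gamma_0\Gamma^{(4)}$ \emph{terms}. The \emph{weight} of $c\in K$ is the least number of terms with sum $c$, possibly infinite. It is subadditive and invariant under multiplication by $\Gamma$. The maps of Lemma~\ref{lem:stable} send terms to terms, so they do not increase it. The weight of \eqref{eq:unit} is the sum of the weights of its coefficients.

\subsubsection{A recursive inequality}
Let $\nu(n,w)$ be the largest number of solutions of an equation with $n$ unknowns and weight at most $w\in[0,\infty]$. Then $\nu(1,w)=1$. For $n\ge2$, an equation with a solution has nonzero coefficients, so $\nu(n,w)=0$ if $w<n$.

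\begin{lemma}[Recursive relation]\label{lem:rec}
There are $C_1\ge1$ and $\lambda\in(0,1)$ such that, for $n\ge2$ and $w<\infty$,
\begin{align}
\nu(n,\infty)&\le1+Q\sum_{k=2}^{n-1}\binom nkC_1^k\,\nu(k,\infty)\,\nu(n-k+1,\infty),\label{eq:rec1}\\
\nu(n,w)&\le1+Q\sum_{k=2}^{n}\binom nkC_1^k\,\nu(k,\lambda w)\,\nu(n-k+1,w).\label{eq:rec2}
\end{align}
\end{lemma}
\begin{proof}
Given a solution with $u_1=1$, write $u_i=\gamma_iv_i^4$ with $\gamma_i\in\Gamma_0$ and $v_i\in\Gamma$. Then $\|v_i/v_j\|\le(2^Q+3)/4\le2^Q$. Call the solution \emph{flat} if $c_i\gamma_i\in c_1K^{(4)}$ for all $i$.

By \eqref{eq:saturated}, all flat solutions have the same $(\gamma_i)$. Fix $l$ with $\phi_l(c_1)\ne0$, so that $\phi_l$ is injective on $c_1K^{(4)}$. If $(u_i)$ is flat, then $(v_i)$ is a solution of the equation with coefficients $\phi_l(c_i\gamma_i)$. This equation does not depend on the solution, and its weight is at most that of \eqref{eq:unit}.

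Iterate this step. Two solutions which remain flat for $Q$ steps have exponents congruent modulo $4^Q>2^{Q+1}$, so they coincide. It therefore suffices to bound the number of non-flat solutions of any equation by the sums over $k$ in \eqref{eq:rec1} and \eqref{eq:rec2}.

Consider a non-flat solution and any $a\ne0$. By \eqref{eq:kernel}, there is $\psi=\psi_{a,l,l'}$ such that the elements $c_i'=\psi(c_i\gamma_i)$ are not all zero. They satisfy $\sum_ic_i'v_i=0$. Let $I$ be a minimal nonempty subset of $\{i:c'_i\ne0\}$ over which this sum vanishes, and set $k=|I|\ge2$. We now choose $a$.
\begin{itemize}
\item For \eqref{eq:rec1}, take $a=c_1$. Then $c'_1=0$, so $k\le n-1$.
\item For \eqref{eq:rec2}, expand the $c_i\gamma_i$ into at most $w$ nonzero terms in total. Take a nonzero $a\in A\Gamma_0$ such that a proportion at least $1/|A\Gamma_0|$ of them lie in $a\Gamma^{(4)}$. These are killed by $\psi$, so $(c'_i)$ has weight at most $\lambda w$, where $\lambda=1-1/|A\Gamma_0|$.
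\end{itemize}
In both cases, there are at most $\binom nkC_1^k$ choices for $I$, $\psi$ and $(\gamma_i)_{i\in I}$, and they determine $(c'_i)_{i\in I}$. Given them, the ratios of the $u_i$ with $i\in I$ have at most $\nu(k,\infty)$, respectively $\nu(k,\lambda w)$, possible values.

Fix these ratios and let $j=\min I$. Merge the unknowns indexed by $I$ into the single unknown $u_j$, with coefficient $\sum_{i\in I}c_iu_i/u_j$. This does not increase the weight. We obtain a solution of a known equation with $n-k+1$ unknowns, which determines $(u_i)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unit}]
By \eqref{eq:rec1} and induction, $\nu(n,\infty)\le(Q(2+2C_1)^n)^{n-2}$ for $n\ge2$. Hence, for some constant $C_2$,
\begin{equation}\label{eq:crude}
\nu(k,\infty)\le Q^{C_2(k-1)}\qquad\text{if }k\le\log_2Q.
\end{equation}
We claim that, for large constants $a,b$ and all positive integers $n\le Q$ and $w$,
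\begin{equation}\label{eq:claim}
\nu(n,w)\le(n-1)!\,(Q^aw^b)^{n-1}.
\end{equation}
The proposition is the case $w=n$.

We argue by induction on $n+w$, and may assume $w\ge n\ge2$. Apply the induction hypothesis to $\nu(n-k+1,w)$ in \eqref{eq:rec2}. The contribution of the index $k$, divided by the right-hand side of \eqref{eq:claim}, is then at most
\[\frac{Qn}{k}\,C_1^k\,\frac{\nu(k,\lambda w)}{(k-1)!\,(Q^aw^b)^{k-1}}.\]
If $k\le\log_2Q$, this is at most $Q^2C_1^kQ^{(C_2-a)(k-1)}$ by \eqref{eq:crude}. If $k>\log_2Q$, then $Qn\le4^k$, and the induction hypothesis for $\lfloor\lambda w\rfloor<w$ bounds it by $(4C_1)^k\lambda^{b(k-1)}$. For $a$ and $b$ large, both bounds are at most $2^{-k}$. They sum to at most $1/2$, and the term $1$ in \eqref{eq:rec2} contributes at most $1/2$ as well.
\end{proof}

\subsubsection{Proof of Theorem~\ref{th:count}}
By primary decomposition \cite[Chapter~3]{Eis}, $M$ embeds in a finite direct sum of finitely generated modules $M'$ with the following property. There is a prime ideal $\mathfrak p$, which is the annihilator of a nonzero element of $M$, such that a power of $\mathfrak p$ kills $M'$ and all elements of $R\setminus\mathfrak p$ act injectively on $M'$. Let $K$ be the fraction field of $R/\mathfrak p$, and let $\xi^u\in K^*$ be the image of $x^u$. As the system is stringless, $x^u-1\notin\mathfrak p$ for $u\ne0$. So $u\mapsto\xi^u$ is injective.

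Choose a power of two $q$ such that $\mathfrak p^qM'=0$ for every summand. Letting $f\in R$ act as $f^q$ makes $M'$ a finitely generated torsion-free module over $R/\mathfrak p$, which embeds in a finite-dimensional vector space over $K$. Taking coordinates, we obtain finitely many additive maps $\theta_j\colon M\to K_j$, with no common nonzero element in their kernels, such that
\[\theta_j(x^{qu}a)=\xi_j^u\,\theta_j(a)\qquad(a\in M,\ u\in\Z^d).\]

List the lamps of a circuit, starting with the given one. Write the $i$-th as the translate by $qu_i$ of a lamp $y_i$ in $[0,q)^d$, so that $\|u_i-u_{i'}\|_\infty\le2^Q$. There are at most $C^n$ choices for $(y_i)$. Fix one, and let $a_i$ be the charge of $y_i$. For each $j$ we have $\sum_i\theta_j(a_i)\xi_j^{u_i}=0$. Partition $\{1,\dots,n\}$ into minimal vanishing subsums. There are at most $n^n$ partitions and, by Proposition~\ref{prop:unit}, at most $Q^{Cn}$ choices for the differences $u_i-u_{i'}$ within the parts.

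A set of indices which is a union of parts for every $j$ defines an admissible subset of the circuit, so it is empty or full. Hence these differences, for all $j$ together, determine the circuit. This proves the first assertion.

For the second, order the circuits of a cluster so that the first contains the given lamp and each other one meets an earlier one. There are at most $2^n$ choices for their sizes, $n^n$ for the lamps at which they are attached, and then $Q^{Cn}$ for the circuits.\qed

\subsection{Extremal combinatorics: confinement in a sparse background}
Let $m$ be an integer, large enough depending on $\partial$. A cluster is \emph{small} if its cost is at most $20\Delta m$. We apply Theorem~\ref{th:count} with $Q=m^2$ and set
\begin{equation}\label{eq:scales}
N=m^{C_0m},\qquad\ell=N^2,\qquad D=N^4.
\end{equation}
The integer constant $C_0\ge1$ is chosen so that, for each lamp $y$, there are at most $N$ small clusters of diameter at most $2^{m^2}$ containing $y$, and together with $y$ they cover at most $N$ lamps. As $m$ is large, $10D\le2^{m^2}$.

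\begin{definition}[Sparse set and chain]
A set $X$ of lamps is \emph{sparse} in a box $B$ if every small cluster inside $B$ contains fewer than $m$ lamps of $X$. A \emph{chain} is a sequence $X_0=\varnothing,X_1,\dots,X_k$ with $X_i=X_{i-1}+\partial v_i$ for some switches $v_i$. It is sparse in $B$ if all $X_i$ are.
\end{definition}

\begin{definition}[Clump]
A circuit is \emph{short} if its size is less than $2m$ and its diameter is less than $\ell$. Join two lamps of $X$ if they belong to a short circuit contained in $X$. The connected components of this graph are the \emph{clumps} of $X$.
\end{definition}

Different clumps may be interlaced in space. The following statement is our substitute for the energy barrier. It makes no assumption outside $B(y,D)$, nor on the length of the chain.

\begin{theorem}[Confinement]\label{th:confine}
Let $X$ be the last set of a chain, and let $y\in X$. If the chain is sparse in $B(y,D)$, then the clump of $y$ in $X$ has at most $N$ lamps and is admissible.
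\end{theorem}

The idea is that the charge inside a box only changes when a switch on its boundary is toggled. We first show that this charge has a representative which remains tied to the boundary by circuits. We then use Theorem~\ref{th:count} to find boxes whose boundaries are not tied to $y$.

\subsubsection{The charge inside a box}
The \emph{rim} of a box $B$ is the set of its lamps at distance at most $\Delta$ from its complement.

\begin{lemma}[The charge stays tied to the rim]\label{lem:rim}
Let $X$ be the last set of a chain which is sparse in $B$, and let $W=X\cap B$. There is a set of lamps $S\subseteq B$ such that
\begin{enumerate}[label=(\alph*)]
\item\label{a} $S+W$ is a disjoint union of circuits of size less than $2m$;
\item\label{b} $|S+Y|\ge|S|$ for every admissible $Y\subseteq B$ with $|Y|\le16\Delta m$;
\item\label{c} each lamp of $S$ lies in the rim, or in a circuit inside $B$ of size at most $4m$ which meets the rim.
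\end{enumerate}
\end{lemma}
\begin{proof}
We argue by induction on the length of the chain, starting with $S=\varnothing$. As in the Aizenman--Lebowitz lemma \cite{AL}, the point is that sizes cannot jump over a forbidden range. Suppose that $S$ is suitable for $W$, and let $\cP$ be the partition in \ref{a}. Each lamp of a member $P\in\cP$ lies in exactly one of $S$ and $W$. So \ref{b} gives
\begin{equation}\label{eq:half}
|P\cap S|\le|P|/2\le|P\cap W|.
\end{equation}
We claim that every circuit $Y\subseteq B$ with $|Y|\le16\Delta m$ satisfies
\begin{equation}\label{eq:touch}
\sum_{P\in\cP:\,P\cap Y\ne\varnothing}|P|<2m\qquad\text{and}\qquad|Y\cap S|<m.
\end{equation}
If the first inequality failed, some of these members would have total size in $[2m,4m)$. Together with $Y$ they would form a small cluster containing at least $m$ lamps of $W$, by \eqref{eq:half}. This contradicts sparseness. Consequently, $Y$ and all members meeting it form a small cluster. If $U$ is its set of lamps, then $U\cap(S+W)$ is the union of these members. Hence $|U\cap S|\le|U\cap W|<m$ by \eqref{eq:half}, which proves \eqref{eq:touch}.

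Now extend the chain by a switch $v$. Then $W$ becomes $W'=W+J$, where $J=\partial v\cap B$. We set $S'=S+J+Y$ for an admissible set $Y$ chosen as follows.

\medskip\noindent\emph{Case 1: $J$ is admissible.} Take $Y=J$. Then $S'=S$ satisfies \ref{b} and \ref{c}.

\medskip\noindent\emph{Case 2: $J$ is not admissible.} Then $\partial v\not\subseteq B$, so $J$ lies in the rim. Among admissible $Y\subseteq B$ with $|Y|\le16\Delta m$, choose one minimising $|S+J+Y|$, and then $|Y|$. Split it into disjoint circuits. By minimality, each of them has more than half of its lamps in $S+J$. So each meets $J$, by \ref{b}, and has size at most $2(m+\Delta)\le4m$, by \eqref{eq:touch}. This proves \ref{c} for $S'$, and shows that $|Y|\le4\Delta m$.

Suppose that \ref{b} fails for $S'$. Then some circuit $Y'\subseteq B$ with $|Y'|\le16\Delta m$ has more than half of its lamps in $S'$. By \eqref{eq:touch},
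\[|Y'|\le2(m+\Delta+4\Delta m)\le12\Delta m.\]
Thus $|Y+Y'|\le16\Delta m$, and $Y+Y'$ would have been a better choice than $Y$.

\medskip
It remains to check \ref{a}. In both cases, $Y$ is a union of at most $\Delta$ circuits of size at most $4m$, and $S'+W'=S+W+Y$. Keep the members of $\cP$ which do not meet $Y$. The rest of $S'+W'$ is admissible, and it has at most $6\Delta m$ lamps by \eqref{eq:touch}. Split it into circuits. By \ref{b} for $S'$, each of them has at least half of its lamps in $W'$. Each is also a small cluster, so sparseness shows that its size is less than $2m$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{th:confine}}
Let $\cK$ be the clump of $y$. Let $\mathcal N$ consist of $y$ and of the lamps of all small clusters inside $B(y,D)$ which contain $y$. Then $|\mathcal N|\le N$.

We first show that
\begin{equation}\label{eq:share}
\text{each }y'\in\cK\setminus\{y\}\text{ lies with }y\text{ in a circuit }Y\subseteq X\cap B(y,D)\text{ with }|Y|<m.
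\end{equation}
Our circuits are those of the binary matroid represented by the charges of the lamps. In any matroid, if two circuits intersect, then any two elements of their union lie in a circuit contained in this union \cite[Section~4.1]{Ox}.

Explore $\cK$ from $y$, one lamp at a time. The lamps found so far satisfy \eqref{eq:share}, so they lie in $\mathcal N$ and there are at most $N$ of them. The short circuit leading to the next lamp $y'$ is therefore contained in $B(y,N\ell)\subseteq B(y,D)$. By the matroid property, $y$ and $y'$ lie in a circuit of size less than $3m$ contained in $X\cap B(y,D)$. By sparseness, its size is less than $m$. This proves \eqref{eq:share} and $|\cK|\le N$.

For $o\in\{0,\dots,\ell-1\}$, tile $\Z^d$ by the boxes $(o,\dots,o)+\ell u+[0,\ell)^d$ with $u\in\Z^d$. A given lamp lies in a rim for at most $2d\Delta$ values of $o$. Since $2d\Delta N<\ell$, we can fix a tiling whose rims avoid $\mathcal N$.

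Let $B$ be a box of this tiling which meets $\cK$. It is contained in $B(y,D)$, so Lemma~\ref{lem:rim} provides a set $S$ and a partition $\cP$ of $S+(X\cap B)$. Suppose that a lamp of $S$ lies in $\cK$, or in a member of $\cP$ meeting $\cK$. Then \eqref{eq:share}, \ref{a} and \ref{c} connect $y$ to the rim of $B$ by at most three circuits of total size at most $7m$. This contradicts the choice of the tiling.

It follows that $\cK\cap B$ is covered by members of $\cP$, and that the members meeting $\cK$ are contained in $X$. They are short, so they are contained in $\cK$. Thus $\cK\cap B$ is a disjoint union of circuits. Summing over $B$ shows that $\cK$ is admissible.\qed

\subsection{Design of a local decoder}
We need two standard facts, valid for any lamp system (compare \cite{H13}).

\begin{lemma}[Local filling]\label{lem:fill}
A nonempty admissible set of diameter at most $a\ge1$ is the syndrome of an error supported within distance $Ca$ of it.
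\end{lemma}
\begin{proof}
Write $R$ as a quotient of the polynomial ring in $2d$ variables representing the $x_i$ and $x_i^{-1}$. Let $(b_j)$ be a Gr\"obner basis of the preimage of $\im\partial$, for an order refining the total degree \cite[Chapter~15]{Eis}. The image of $b_j$ is the syndrome of a fixed error $e_j$. After a translation, the given set lifts to an element of degree at most $da$. Division writes it as $\sum_jf_jb_j$ with $\deg f_j\le da$, and $\sum_jf_je_j$ is the required error.
\end{proof}

For $2\Delta<a\le L/10$, cut each axis of the torus into intervals of length between $a$ and $2a$. We call their products \emph{$a$-blocks}. Two blocks are adjacent if they are at distance $1$. An \emph{animal} is a connected set of $\lfloor L/(10a)\rfloor$ blocks.

\begin{lemma}[Islands]\label{lem:islands}
If an error has empty syndrome and is supported on a set of blocks containing no animal, then it belongs to $\cS$.
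\end{lemma}
\begin{proof}
Distinct components of the set of blocks are at distance more than $2\Delta$, so the restriction of the error to each of them has empty syndrome. It has diameter at most $L/5$, so it lifts to an element of $\ker\partial$.
\end{proof}

Now let $L\ge50D$. For each admissible set $\cK$ of diameter at most $N^3$ on the torus, fix an error $e(\cK)$ given by Lemma~\ref{lem:fill}. For any set $X$ of lamps, define
\begin{equation}\label{eq:Phi}
\Phi(X)=\sum e(\cK),
\end{equation}
where the sum runs over the clumps of $X$ which have at most $N$ lamps and are admissible.

\begin{corollary}[The decoder follows the chain]\label{cor:decoder}
Consider a chain $X_i=X_{i-1}+\partial v_i$ on the torus, and set
\[Z_i=v_i+\Phi(X_{i-1})+\Phi(X_i).\]
Then $Z_i$ is supported in $B(v_i,D)$. If the chain is sparse in $B(v_i,2D)$, then $Z_i\in\cS$.
\end{corollary}
\begin{proof}
The sets $X_{i-1}$ and $X_i$ have the same clumps at distance more than $\ell+\Delta$ from $v_i$, since a short circuit meeting such a clump avoids $\partial v_i$. Their contributions to $Z_i$ cancel. All other contributions are supported within distance $CN^3\le D$ of $v_i$.

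Assume that the chain is sparse in $B(v_i,2D)$. Theorem~\ref{th:confine} only involves what happens in a ball, so it applies on the torus after lifting the switches toggled near that ball. Hence each of the remaining clumps of $X_{i-1}$ and of $X_i$ appears in \eqref{eq:Phi}. Therefore $\partial Z_i=\partial v_i+X_{i-1}+X_i=\varnothing$, and $Z_i$ lifts to an element of $\ker\partial$.
\end{proof}

\section{Probabilistic arguments}\label{sec:proba}
\subsection{Lower bound via confinement}\label{subsec:lower}
The lamps need not be independent under $\pi$, but the following Griffiths-type inequality is enough.

\begin{lemma}\label{lem:dom}
For any set $S$ of lamps, $\pi(S\subseteq\omega)\le z^{|S|}$.
\end{lemma}
\begin{proof}
The function $\eta\mapsto z^{|\eta|}$ on sets of lamps has nonnegative Fourier coefficients. Its sum over a coset of a subspace is therefore at most its sum over the subspace. The sets $\omega\setminus S$, for syndromes $\omega\supseteq S$, form either a coset of the space of syndromes avoiding $S$ or the empty family. Hence
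\[\sum_{\omega\supseteq S}z^{|\omega|}\le z^{|S|}\sum_{\omega\cap S=\varnothing}z^{|\omega|}.\qedhere\]
\end{proof}

Say that a syndrome $\omega$ is \emph{crowded} in a box if some small cluster inside the box contains at least $m/2$ lamps of $\omega$. If neither $\omega$ nor $\omega'$ is crowded in a box, then $\omega+\omega'$ is sparse in it.

A box of side at most $10D$ contains at most $r(10D)^dN$ small clusters, and each has at most $2^{20\Delta m}$ subsets of lamps. By Lemma~\ref{lem:dom}, for any $k$ disjoint such boxes,
\begin{equation}\label{eq:crowded}
\pi(\omega\text{ is crowded in all of them})\le\left(m^{Cm}e^{-\beta m}\right)^k\le e^{-\beta mk/2},
\end{equation}
provided that $m\le e^{\beta/C}$ for a large enough $C$.

\begin{proof}[Proof of Theorem~\ref{th:lower}]
Let $m$ be the largest integer for which $50D\le L$. By \eqref{eq:scales}, we have $L\le m^{Cm}$ and
\[\frac{\ln L}{C\ln\ln L}\le m\le\ln L.\]
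In particular, $m$ is large and, by the assumption on $L$, the ratio $(\ln m)/\beta$ is as small as we wish.

Let $\cG$ be the set of syndromes which are not crowded in any ball of radius $2D$. By \eqref{eq:crowded}, $\pi(\cG^c)\le L^de^{-\beta m/2}$. Join two elements of $\cG$ if they differ by some $\partial v$. In each connected component, choose a syndrome $\omega^*=\partial E^*$, and set
\[F(\omega)=E^*+\Phi(\omega+\omega^*)\]
on that component. Outside $\cG$, let $F(\omega)$ be any error with syndrome $\omega$.

Adding $\omega^*$ to a path in $\cG$ which starts at $\omega^*$ gives a chain which is sparse in all balls of radius $2D$. By Corollary~\ref{cor:decoder},
\[v+F(\omega)+F(\omega+\partial v)\in\cS\qquad\text{whenever }\omega,\ \omega+\partial v\in\cG.\]
Since $F(\omega^*)=E^*$, this shows that $\partial F(\omega)=\omega$ on $\cG$, so $F$ is a decoder. It also shows that the class of $E_t+F(\omega_t)$ modulo $\cS$ can only change at a jump which starts or ends outside $\cG$. The rates are at most $1$, so by reversibility the stationary rate of such jumps is at most
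\[\kappa:=2sL^d\pi(\cG^c)\le m^{Cm}e^{-\beta m/2}\le\tfrac12e^{-\beta m/4}.\]
Hence $\varepsilon_F(t)\le\kappa t$. Moreover, for any logical observable $\chi$, the dressing $f(E)=\chi(E+F(\partial E))$ satisfies $\mu(f^2)=1$ and $\cD(f)\le2\kappa$. The lower bound on $m$ completes the proof.
\end{proof}

The same argument, with $\omega_0$ in place of $\omega^*$, shows that $E_0+E_t+\Phi(\omega_0+\omega_t)\in\cS$ except with probability $(1+t)\kappa$. There are at most $rN\le rL$ short circuits up to translation. Once this list is known, $\Phi$ is computed in time polynomial in $L$, by finding the clumps and solving linear systems.

\subsection{Large volumes via percolation}
On larger tori, crowded boxes do occur. Corollary~\ref{cor:decoder} confines the damage to their vicinity, and we remove it by a percolation argument of the type used in \cite{KP,Got}.

\begin{proof}[Proof of Theorem~\ref{th:large}]
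Let $m=\lfloor e^{\beta/C_*}\rfloor$ for a large constant $C_*$, and let $t\le e^{m+1}$. Cut the torus into $D$-blocks, so that animals have $n=\lfloor L/(10D)\rfloor$ blocks. A set of blocks is \emph{thin} if it contains fewer than $n/2$ blocks of each animal. An error is thin if it is supported on a thin set. By Lemma~\ref{lem:islands}, two thin errors with the same syndrome agree modulo $\cS$.

Define $G(X)$ as the sum of $\Phi(X)$ and a thin error with syndrome $X+\partial\Phi(X)$, if there is one, and arbitrarily otherwise.

Let $b^+$ be the $3D$-neighbourhood of a block $b$. Call $b$ \emph{bad} if $\omega_{t'}$ is crowded in $b^+$ for some $t'\le t$. Apply Corollary~\ref{cor:decoder} to the chain of successive values of $\omega_0+\omega_{t'}$. We have
\[E_0+E_t+\Phi(\omega_0+\omega_t)=\sum_iZ_i,\]
and each $Z_i\notin\cS$ is supported on bad blocks. So $G$ succeeds if the set of bad blocks is thin.

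We construct the dynamics from independent rate $1$ Poisson clocks on the switches. Cut $[0,t]$ into $H=D^{2d+1}$ equal intervals. Call $b$ \emph{busy} if, during one of these intervals, there are two rings within distance $\Delta$ of $b^+$. This has probability at most
\[H\left(CD^dt/H\right)^2\le Ct^2/D,\]
which tends to $0$ as $m\to\infty$. If $b$ is bad but not busy, then the syndrome is crowded in $b^+$ at one of the $H+1$ endpoints of the intervals. Thus, if the set of bad blocks is not thin, one of the following occurs.

\medskip\noindent\emph{Case 1: some animal contains at least $n/4$ busy blocks.} There are at most $L^dC^n$ choices of an animal and a subset of it. Being busy is a family of events with bounded range of dependence on the lattice of blocks. So this case has probability at most $L^dC^n(Ct^2/D)^{n/C}\le L^de^{-n}$.

\medskip\noindent\emph{Case 2: at one of the endpoints, the syndrome is crowded in $b^+$ for at least $n/(8H)$ blocks $b$ of some animal.} Among these blocks, we can select $k=\lceil n/(CH)\rceil$ with disjoint boxes $b^+$. List them in the order in which they are visited by a walk of length at most $2n$ covering the animal. The coordinates of the increments of this list have absolute values summing to at most $2dn$. So the number of possible lists is at most
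\[L^d\,2^{dk}\binom{2dn+dk}{dk}\le L^d(CH)^{dk}\le L^dm^{Cmk}.\]
By stationarity and \eqref{eq:crowded}, for $C_*$ large this case has probability at most
\[(H+1)L^d\left(m^{Cm}e^{-\beta m/2}\right)^k\le(H+1)L^de^{-k}.\]

\medskip
For fixed $\beta$, both $n$ and $k$ grow linearly in $L$, which proves the theorem.
\end{proof}

\subsection{Upper bound via screening}
The mechanism behind Theorem~\ref{th:upper} is that, at scale $e^{C\beta}$, a random set of lamps can absorb any local charge. We implement it with a coupling of Edwards--Sokal type \cite{ES}.

Let $n=\lceil z^{-2}\rceil$, and let $C_3$ be a large constant. Given a set $\cF$ of lamps, call a lamp $y$ \emph{screened} if there is an error $e_y$ supported in $B(y,C_3n)$ with $\{y\}+\partial e_y\subseteq\cF$.

\begin{lemma}[Screening]\label{lem:screen}
Consider an irredundant system and $\beta\ge C$. If $\cF$ contains each lamp independently with probability $z$, then a given lamp fails to be screened with probability at most $Ce^{-\sqrt n/C}$.
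\end{lemma}
\begin{proof}
Let $g\ne0$ satisfy $gM=0$. The translates of $g$ times the basis vectors of $R^r$ are admissible and linearly independent. A box of side $n$ contains at least $r(n-C)^d$ of them. So the charges of its lamps span a space of dimension at most $C_4n^{d-1}$, for some constant $C_4$.

Let $\cF'$ be a Bernoulli set of density $\delta=2C_4/n$. Call $y$ \emph{free} if its charge is not in the span of the charges of the lamps of $(\cF'\setminus\{y\})\cap B(y,n)$. This event is independent of $\{y\in\cF'\}$. The free lamps of $\cF'$ in a box of side $n$ have linearly independent charges. Taking expectations and using translation invariance gives
\[\delta n^d\,\bbP(y\text{ is free})\le C_4n^{d-1},\]
so $y$ is free with probability at most $1/2$.

The set $\cF$ dominates the union of $\lfloor z/\delta\rfloor\ge\lfloor\sqrt n/(2C_4)\rfloor$ independent copies of $\cF'$. By Lemma~\ref{lem:fill}, $y$ is screened unless it is free for all of them.
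\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:upper}]
Let $f$ be a dressing of $\chi$, and write $\nabla_ef(E)=f(E+e)-f(E)$. Toggling the switches of an error $e$ one at a time and using the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:paths}
\mu\left((\nabla_ef)^2\right)\le e^{C\beta|e|}\sum_{v\in e}\mu\left(c_v(\nabla_vf)^2\right).
\end{equation}
If $L\le Cn$, apply this to an error $e$ with $\partial e=\varnothing$ and $\chi(e)=-1$. Then $\nabla_ef=-2f$, so $\mu(f^2)\le e^{C\beta n^d}\cD(f)$. We now prove the same inequality when $L/n$ is large.

Call a site \emph{exposed} if one of its switches toggles a lamp which is not screened. Call $\cF$ \emph{good} if the set of $n$-blocks with an exposed site contains no animal. This is an increasing property. For a Bernoulli set of density $z$, a block has an exposed site with probability at most $Cn^de^{-\sqrt n/C}$, and these events have bounded range of dependence on the lattice of blocks. A union bound over animals shows that such a set is good with probability at least $1/2$.

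Fix a good $\cF$. For each switch $v$ at a site which is not exposed, set
\[\tilde v=v+\sum_{y\in\partial v}e_y.\]
It belongs to the subspace $V=\{E:\partial E\subseteq\cF\}$.

We claim that every logical observable $\chi'$ equals $-1$ at some $\tilde v$. Otherwise,
\[\chi''(E)=\chi'(E)\prod_{y\in\partial E\text{ screened}}\chi'(e_y)\]
is a logical observable which equals $1$ on every switch outside the exposed sites. It is therefore the commutation sign with a Pauli operator supported on exposed sites. This operator commutes with all generators, because $\chi''$ is trivial on $\cS$. By Lemma~\ref{lem:islands} it is a product of generators, so $\chi''$ is trivial on all errors with empty syndrome. This is a contradiction.

Expanding in characters of the syndrome shows that $f$ is a linear combination of logical observables. By the claim and Parseval's identity on $V$,
\begin{equation}\label{eq:parseval}
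4\sum_{E\in V}f(E)^2\le\sum_v\sum_{E\in V}(\nabla_{\tilde v}f(E))^2\le\sum_v\sum_{e\subseteq B(v,Cn)}\ \sum_{E\in V}(\nabla_ef(E))^2.
\end{equation}

Finally, sample $E$ from $\mu$, and let $\cF$ be the union of $\partial E$ and an independent Bernoulli set of density $z$. The probability of $(E,\cF)$ is proportional to $z^{|\cF|}(1-z)^{-|\cF|}\mathbf 1_{\partial E\subseteq\cF}$. So, given $\cF$, the error $E$ is uniform on $V$. Given $E$, the set $\cF$ is good with probability at least $1/2$. By \eqref{eq:parseval} and \eqref{eq:paths},
\[\frac{\mu(f^2)}2\le\bbE\left[f(E)^2\mathbf 1_{\cF\text{ is good}}\right]\le\sum_v\sum_{e\subseteq B(v,Cn)}\mu\left((\nabla_ef)^2\right)\le e^{C\beta n^d}\cD(f).\]
As $n=\lceil e^{4\beta}\rceil$, the theorem follows from \eqref{eq:tmem}.
\end{proof}

\section{Applications to quantum and classical codes}\label{sec:applications}
Let $f,g\in R$ be nonzero and coprime, and let a bar denote the substitution $x_i\mapsto x_i^{-1}$. Place two qubits at each site. Write $X(a,b)$ for the product of the operators $X$ on the first qubits at the sites of $a\in R$ and on the second qubits at the sites of $b\in R$, and similarly for $Z(a,b)$. Consider the code generated by the translates of $X(g,f)$ and $Z(\bar f,\bar g)$.

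The syndrome of $X(a,b)$ is $af+bg$, and that of $Z(a,b)$ is $a\bar g+b\bar f$. Since $f$ and $g$ are coprime, these vanish only on multiples of the generators, so the code is topological. Its charge module is
\[M=R/(f,g)\oplus R/(\bar f,\bar g).\]
It is killed by $f\bar f$, so the code is irredundant. The two summands are exchanged by the bar. Hence the code is stringless as soon as $R/(f,g)$ is a domain in which the monomials are distinct.

The cubic code \cite{H11,H13} is the case $d=3$ with
\[f=1+x_1+x_2+x_3,\qquad g=1+x_1x_2+x_2x_3+x_3x_1.\]
It encodes at least two qubits for every $L\ge2$ \cite{BH13}.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\F_4=\F_2(\zeta)$. Substituting $x_3=1+x_1+x_2$ in $g$ gives
\[1+x_1+x_2+x_1^2+x_1x_2+x_2^2=(1+\zeta x_1+\zeta^2x_2)(1+\zeta^2x_1+\zeta x_2),\]
which is irreducible over $\F_2$. So $f$ and $g$ are coprime, and $R/(f,g)$ is a localisation of a domain. It maps to $\F_4(t)$ by
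\[(x_1,x_2,x_3)\mapsto(t,\ \zeta+\zeta^2t,\ \zeta^2+\zeta t).\]
These three linear polynomials have distinct roots $0$, $\zeta^2$ and $\zeta$, so they are multiplicatively independent. The cubic code is therefore stringless.

The upper bound is Theorem~\ref{th:upper}. For the lower bound, take $L=\lfloor\exp(e^{\beta/C})\rfloor$ with the constant of Theorem~\ref{th:lower}. That theorem gives $\tmem(\beta,L)\ge L$.
\end{proof}

Theorems~\ref{th:lower}--\ref{th:upper} apply in the same way to the fractal spin liquids of Yoshida \cite{Y}, given by $f=x_2+a(x_1)$ and $g=x_3+b(x_1)$, whenever $x_1$, $a$ and $b$ are multiplicatively independent.

We close by returning to the triangular plaquette model in dimension $d\ge2$. Here $r=s=1$ and, up to a reflection, $\partial$ is multiplication by $1+x_1+\dots+x_d$. The module $M$ is a domain in which $x_1,\dots,x_{d-1}$ and $x_d=1+x_1+\dots+x_{d-1}$ are multiplicatively independent, so the model is stringless. The group $\cS$ is trivial, and $E+F(\partial E)$ is a groundstate for every spin configuration $E$.

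\begin{corollary}[The plaquette model as a classical memory]
For $d\ge2$ there exists $C$ such that the following holds for $\beta\ge C$ and $C\le L\le\exp(e^{\beta/C})$. There is a map from spin configurations of the triangular plaquette model on $(\Z/L\Z)^d$ to its groundstates, which commutes with the action of the group of groundstates, and whose value under the stationary Glauber dynamics changes at rate at most $L^{-\beta/(C\ln\ln L)}$.\qed
\end{corollary}

For $d=2$ and $L=2^j-1$ there are $2^{L-1}$ groundstates. The model then stores $L-1$ bits for a time which, for suitable $j$, is doubly exponential in $\beta$, although it has a unique Gibbs measure at every temperature \cite{BHM}.

\end{document}
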